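\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\G}{\mathbf{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Approximation of the Einstein static universe]{Approximation of the Einstein static universe by vacuum black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct static vacuum spacetimes with positive cosmological constant in which many small black holes fill a closed universe, and which converge to the dust-filled Einstein static universe. This solves the static case of a problem going back to Lindquist and Wheeler. We also obtain smooth Einstein metrics on connected sums of $\Ss^2\times\Ss^2$ which collapse to the round three-sphere, and four-manifolds whose moduli space of positive Einstein metrics has arbitrarily many components. The linear theory of each horizon reduces to the Dirichlet-to-Neumann operator of a spherical capacitor.
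\end{abstract}

\maketitle

\section{Introduction}

Cosmological models describe matter as a continuous dust, although matter is in fact gathered into bodies with empty space between them. A basic question is whether the first picture is a limit of the second. Lindquist and Wheeler \cite{LW} proposed in 1957 to replace the dust of a closed Friedmann universe by a lattice of black holes, and built an approximate solution out of Schwarzschild cells. Clifton, Rosquist and Tavakol \cite{CRT} studied exact initial data of this kind, and Korzy\'nski \cite{Kor} found the continuum limit of such data. The evolution has been studied numerically and perturbatively; see the survey \cite{BCDKR}. As far as we know, no sequence of exact vacuum spacetimes has been shown to converge to a dust-filled Friedmann model. Here we solve this problem for the oldest such model, the static universe of Einstein.

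The same question arises in Riemannian geometry. Cheeger and Tian \cite{CT} proved that Einstein four-manifolds with bounded Einstein constant and bounded Euler characteristic have locally bounded curvature away from finitely many points, even when they collapse. Foscolo \cite{Fos} gave examples on the $K3$ surface which collapse to a flat three-dimensional orbifold. Without the topological bound one may ask whether the curvature must stay bounded anywhere, and whether a smooth limit must satisfy the reduced Einstein equations. We show that both answers are no.

We normalize the cosmological constant to be $1$. Let $(M,g)$ be a compact three-manifold with boundary and let $V$ be positive in its interior. We consider the over-determined problem
\begin{equation}\label{static}
\begin{cases}
\nabla^2V=V(\Ric_g-g),\quad \Delta_gV=-V&\text{in }M,\\
V=0,\quad |\nabla V|=\kappa&\text{on }\partial M,
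\end{cases}
\end{equation}
where $\kappa>0$ is a constant. The first line says that $-V^2dt^2+g$ is a vacuum spacetime. Each component $\Sigma$ of $\partial M$ is a horizon, and we call $(|\Sigma|/16\pi)^{1/2}$ its mass. The surface gravity $|\nabla V|$ is always locally constant on $\partial M$, but we require it to be the same on all the horizons.

The Einstein static universe is the unit sphere $(\Ss^3,g_{\Ss^3})$ with $V\equiv1$. It does not solve \eqref{static} anywhere, since it contains dust of density $1/4\pi$ and total mass $\pi/2$.

\begin{thm}\label{thm1}
There exist integers $N_n\to\infty$, sets $\cA_n\subset\Ss^3$ of $N_n$ points, and smooth solutions $(M_n,g_n,V_n)$ of \eqref{static} with the following properties. The manifold $M_n$ is the complement in $\Ss^3$ of $N_n$ disjoint topological balls, one about each point of $\cA_n$, and
\begin{enumerate}[\rm(i)]
\item the sets $\cA_n$ become equidistributed, and every horizon has mass $(1+o(1))\pi/(2N_n)$;
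\item whenever $N_nR_n\to\infty$, we have $|g_n-g_{\Ss^3}|+|V_n-1|\to0$ uniformly outside the $R_n$-neighborhood of $\cA_n$.
\end{enumerate}
\end{thm}

These spacetimes are static, so the convergence is uniform for all time. Because the surface gravities agree, $V_n^2d\theta^2+g_n$ closes up to a smooth metric on a closed four-manifold.

\begin{thm}\label{thm2}
There exist Einstein metrics $\G_n$ on $\#_{N_n-1}(\Ss^2\times\Ss^2)$, with $\Ric_{\G_n}=\G_n$, which converge to the unit round $\Ss^3$ in the measured Gromov--Hausdorff sense. Their curvature blows up over every open subset of $\Ss^3$. Every round lens space is likewise a limit of closed Einstein four-manifolds.
\end{thm}

\begin{thm}\label{thm3}
For every $\ell$ there exists $N$ such that $\#_{N-1}(\Ss^2\times\Ss^2)$ carries $\ell$ metrics with $\Ric_\G=\G$ and pairwise different volumes. In particular, its moduli space of positive Einstein metrics has at least $\ell$ components.
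\end{thm}

Examples like those of Theorem \ref{thm3} are known in higher dimensions \cite{WZ}, but we know of none in dimension four. Our theorems leave the expanding Friedmann models open. Also, our lattices are not isotropic: the holes lie on nested tori, and are much closer to each other than the tori are.

Static solutions with several black holes are recent; see \cite{Amb} for the earlier state of the classification problem. Dias, Gibbons, Santos and Way \cite{DGSW} found binaries numerically. LeFloch and Rozoy \cite{LR1,LR2} and McCormick \cite{McC} proved existence by gluing small black holes into de Sitter or Schwarzschild--de Sitter space. There a fixed number of holes perturb a given vacuum solution, whereas here the holes have total mass of order one and their limit is not a vacuum. According to \cite{LR2}, which is our source for this result, Ozuch has constructed positive Einstein four-manifolds that yield axisymmetric spacetimes with arbitrarily many horizons. We therefore claim no novelty for the mere existence of Einstein four-manifolds with many horizons.

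One step of our linear analysis uses an operator from the construction of critical capacitors by Fall, Minlend and Ratzkin \cite{FMR}. They correct an explicit approximate solution in weighted H\"older spaces, and then invert a Dirichlet-to-Neumann operator $\mathbb L$ modulo its kernel, which consists of the translations. After the conformal change of Bunting and Masood-ul-Alam \cite{BM}, a Schwarzschild horizon is such a capacitor, and the same operator $\mathbb L$ governs its deformations. We also borrow the Bianchi gauge from DeTurck \cite{DeT}, the style of the linear estimates from Pacard and Rivi\`ere \cite{PR}, and the use of fine lattices on tori in $\Ss^3$ from Kapouleas and Yang \cite{KY} and Wiygul \cite{Wiy}.

The paper is organized as follows. Section \ref{sec:reform} moves the problem to a closed four-manifold. In Section \ref{sec:prelim} we build explicit metrics which are Einstein away from $k$ tori, and which approach the Einstein universe as $k\to\infty$. In Section \ref{sec:approx} we fix $k$ and put $m^2$ black holes on each torus. We carry out the linear analysis in Section \ref{sec:linear}, and solve the nonlinear problem for large $m$ in Section \ref{sec:nonlinear}. We prove the three theorems in Section \ref{sec:conv}. The appendix derives the conformal identities we use.

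\section{Reformulation of the problem}\label{sec:reform}

Let $M$ be the complement of $N$ disjoint open balls in $\Ss^3$. We obtain a closed manifold $X=\partial(M\times\mathbb D^2)$ from $M\times\Ss^1$ by shrinking the circles over $\partial M$ to points. As $M$ is a boundary connected sum of $N-1$ copies of $\Ss^2\times[0,1]$, we have $X\cong\#_{N-1}(\Ss^2\times\Ss^2)$.

The group $O(2)$ acts on the circle factor, and we give the angle $\theta$ the period $2\pi/\kappa$. A smooth $O(2)$-invariant metric on $X$ has the form $\G=V^2d\theta^2+g$. Smoothness along the fixed spheres gives the second line of \eqref{static}, and $\Ric_\G=\G$ is equivalent to the first line. Thus it suffices to find $O(2)$-invariant Einstein metrics on $X$.

For a symmetric two-tensor $h$ and a one-form $W$, which we identify with a vector field, we write
$$\beta h=-\operatorname{div}h+\tfrac12d\tr h,\qquad\delta^*W=\tfrac12\mathscr{L}_W\G,\qquad\Box W=\nabla^*\nabla W-\Ric(W),$$
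where $\mathscr L$ is the Lie derivative. If $\Ric'$ is the linearized Ricci tensor and $\Delta_L$ the Lichnerowicz Laplacian, then \cite[Chapter 1]{Bes}
\begin{equation}\label{bianchi}
\Ric'(h)=\tfrac12\Delta_Lh-\delta^*\beta h,\qquad2\beta\delta^*=\Box,\qquad\beta(\Ric_\G-\G)=0.
\end{equation}

\section{Preliminary computations}\label{sec:prelim}

\subsection{Notation}
Let $x_0=\theta$ and $x_1,x_2\in\R/2\pi\mathbb Z$, and consider
$$\bar\G=V^2d\theta^2+\bar g,\qquad\bar g=dr^2+a^2dx_1^2+b^2dx_2^2,$$
where $(f_0,f_1,f_2)=(V,a,b)$ are functions of $r$. Set $D=Vab$ and $P_i=Df_i'/f_i$. Then $\Ric_{\bar\G}=\bar\G$ if and only if
\begin{equation}\label{ode}
P_i'=-D\quad(i=0,1,2),\qquad D^2=-(P_0P_1+P_0P_2+P_1P_2).
\end{equation}
In that case $D'=\sum P_i$ and $D''=-3D$. In the variable $t$ with $dt=D\,dr$, each $P_i$ is affine with slope $-1$. These are the metrics of Linet and Tian \cite{Lin,Tia}.

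\subsection{Metrics with thin shells}
We join solutions of \eqref{ode} along $k$ tori, which we call shells, as in \cite{Isr}. Take $s,p,q\in\R^k$ with $p,q$ small and
\begin{equation}\label{srange}
\sum_js_j=\frac12,\qquad\frac1{4k}\le s_j\le\frac1k.
\end{equation}
We define $P_0,P_1,P_2$ on $[0,\frac12]$ to have slope $-1$ in $t$, to satisfy $P_0(0)=P_2(0)=P_1(\frac12)=0$, and to have the jumps
\begin{equation}\label{jumps}
[P_0]_j=s_j,\qquad[P_1]_j=p_j-s_j,\qquad[P_2]_j=q_j-s_j
\end{equation}
at points $t_1<\dots<t_k$. Note that $P_0(\frac12)=0$. We define $D^2$ by \eqref{ode}, and choose the $t_j$ so that it is continuous.

To see that this is possible, first take $p=q=0$. Put $S_j=s_1+\dots+s_j$ and $\tau=2t$. Between $t_j$ and $t_{j+1}$ we have
\begin{equation}\label{explicit}
P_0=S_j-t,\quad P_1=1-\tau-P_0,\quad P_2=-\tau-P_0,\quad D^2=\tau(1-\tau)+P_0^2.
\end{equation}
Two consecutive expressions for $D^2$ differ by a nonconstant affine function, whose root is $t_j=(S_{j-1}+S_j)/2$. Moreover $D^2$ is positive on $(0,\frac12)$ and has simple zeros at the ends. These properties persist for small $p,q$, and the $t_j$ depend continuously on the parameters.

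Next we define $r\in[0,L]$ and continuous functions $f_i$ by $dr=dt/D$ and $d\log f_i=P_iD^{-2}dt$. Since $dD^2/dt=2\sum P_i$, the ratio $Vab/D$ is constant. We fix the three constants of integration by
$$Vab=D,\qquad Vb=P_1\ \text{ at }t=0,\qquad Va=-P_2\ \text{ at }t=\tfrac12.$$
Then $a'(0)=1$ and $b'(L)=-1$. Near $r=0$ the functions $V$ and $b$ are multiples of $\cos^{2/3}(\sqrt3r/2)$, and $a=\frac2{\sqrt3}\sin(\sqrt3r/2)\cos^{-1/3}(\sqrt3r/2)$. The situation near $r=L$ is symmetric. Using the map
$$(r,x_1,x_2)\mapsto\Big(\sin\frac{\pi r}{2L}\,e^{ix_1},\ \cos\frac{\pi r}{2L}\,e^{ix_2}\Big)$$
we regard $(\bar g,V)$ as defined on $\Ss^3$. The metric $\bar\G$ is continuous, and it is smooth and Einstein away from the shells $\{r=r_j\}$. We write $V_j,a_j,b_j,D_j$ for the values on the $j$th shell.

\begin{lem}\label{lem:close}
There exist a constant $C_0$ independent of $k$, and constants $\delta_k>0$, such that $|V-1|+|\bar g-g_{\Ss^3}|\le C_0/k$ whenever \eqref{srange} holds and $|p_j|,|q_j|\le\delta_k$.
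\end{lem}

\begin{proof}
It suffices to show that the four functions
\begin{equation}\label{ratios}
\frac{D}{\sqrt{\tau(1-\tau)}},\qquad V,\qquad\frac a{\sqrt\tau},\qquad\frac b{\sqrt{1-\tau}}
\end{equation}
are $1+\cO(1/k)$. Indeed, $r$ and $L-r$ then agree with $\arcsin\sqrt\tau$ and $\arccos\sqrt\tau$ up to factors $1+\cO(1/k)$, and the lemma follows.

The functions \eqref{ratios} depend continuously on the parameters in the supremum norm, so we may take $p=q=0$. Then $|P_0|$ is the distance from $t$ to $\{S_0,\dots,S_k\}$, and so $|P_0|\le\frac12\min\{\tau,1-\tau,1/k\}$. This bounds the first function. By \eqref{explicit},
\begin{equation}\label{VaVb}
\log\frac{Vb}{\sqrt{1-\tau}}=\int_0^\tau\frac{P_0^2\,d\tau'}{2(1-\tau')D^2},\qquad
\log\frac{Va}{\sqrt\tau}=\int_\tau^1\frac{P_0^2\,d\tau'}{2\tau'D^2}.
\end{equation}
Both integrals are $\cO(1/k)$, and $V=(Va)(Vb)/D$.
\end{proof}

We will see that a shell of identical black holes corresponds to
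\begin{equation}\label{balance}
p=q=0,\qquad s_j=\sigma V_j^2\quad(1\le j\le k)
\end{equation}
for some $\sigma>0$. The strict inequality below is needed only for Theorem \ref{thm3}.

\begin{lem}\label{lem:sigma}
If \eqref{balance} holds, then $1<2k\sigma\le1+\cO(1/k)$.
\end{lem}

\begin{proof}
The upper bound follows from $\sigma\sum V_j^2=\frac12$ and Lemma \ref{lem:close}. Set
$$I=\int_0^1\frac{P_0^2}{D^2}\,d\tau,\qquad K=\int_0^1\log\frac{D^2}{\tau(1-\tau)}\,d\tau>0.$$
By \eqref{VaVb} and Fubini's theorem, $\int\log V\,dt=I/2-K/4$. Integration by parts gives $\int\log V\,dP_0=-I/2$. The measure $dt+dP_0$ is the sum of the point masses $s_j$ at $t_j$, so $\sum s_j\log V_j=-K/4$. By Jensen's inequality,
$$-\frac K2=\sum_js_j\log\frac{s_j}\sigma\ge-\frac12\log(2k\sigma).\qedhere$$
\end{proof}

\subsection{Deformations between the shells}
Let $\cN$ be the space of one-forms $y(r)dr$ which are smooth on the complement of the shells and solve $\Box_{\bar\G}(y\,dr)=0$ there. This is a second order ODE, and regularity at the circles $r=0,L$ imposes one condition each, so $\dim\cN=2k$. Fix a smooth function $\chi(r)\ge0$ supported in the middle thirds of the $k+1$ intervals between $0,r_1,\dots,r_k,L$, nonzero in each of them, and depending continuously on the parameters. Let $\Pi$ be the $L^2(\bar\G)$-orthogonal projection onto $\chi\cN$. By uniqueness for the ODE,
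\begin{equation}\label{Ninj}
W\in\cN\ \text{ and }\ \int\chi|W|^2=0\quad\Longrightarrow\quad W=0.
\end{equation}
In particular $\Pi$ is injective on $\cN$.

\begin{lem}\label{lem:bulk}
Let $h$ be a diagonal tensor depending only on $r$, which is smooth on the complement of the shells and tends to zero at the shells. If
$$\Ric'(h)-h+\delta^*(1-\Pi)\beta h=0$$
with respect to $\bar\G$, then $h=0$.
\end{lem}

\begin{proof}
Near a shell the equation is a regular linear ODE, so $h$ is smooth up to the shell from each side. Let $W=(1-\Pi)\beta h$. Applying $\beta$ and using \eqref{bianchi} gives $W\in\cN$. As $\Pi W=0$, we get $W=0$. Hence $h$ solves the linearized Einstein equation.

We claim that on each interval $h=\mathscr L_Y\bar\G$ for some $Y=y(r)\partial_r$ vanishing at the shells. Write $h=2\nu\,dr^2+2\sum v_if_i^2dx_i^2$ and $v=\sum v_i$. The tensor $\mathscr L_Y\bar\G$ has $\nu=y'$ and $v_i=yP_i/D$. The variation $\dot P_i$ of $P_i$ satisfies
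\begin{equation}\label{linode}
\dot P_i=Dv_i'+(v-\nu)P_i,\qquad\dot P_i'=-(v+\nu)D.
\end{equation}

Consider first $[0,r_1]$. Subtract $\mathscr L_Y\bar\G$ with $y=\int_0^r\nu$. Now $\nu=0$, and $v_1(0)=0$ by smoothness. Summing \eqref{linode} gives $(Dv)''=-3Dv$, so $v$ is constant. Then each $Dv_i'$ is constant, and it vanishes at $r=0$. Thus the $v_i$ are constant and $v_1=0$. The original tensor vanishes at $r_1$, so $v_i+yP_i/D=0$ there. Since $P_1>0$, we get first $y(r_1)=0$ and then $v_i=0$. The interval $[r_k,L]$ is treated in the same way.

Consider now $[r_j,r_{j+1}]$. Subtracting $\mathscr L_Y\bar\G$ adds $D(y/D)'$ to $v-\nu$. We can therefore choose $y$, vanishing at both ends, so that $v-\nu$ becomes a constant $\gamma$. The $v_i$ still vanish at both ends. By \eqref{ode}, the quantities $Q_i=P_i-D'/3$ are constant and
\begin{equation}\label{constraint}
\tfrac13\Big(\sum P_i\Big)^2+D^2=\tfrac12\sum Q_i^2.
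\end{equation}
By \eqref{linode}, $D(v_i-v/3)'=\dot Q_i-\gamma Q_i$ is constant. The boundary values force $v_i=v/3$ and $\dot Q_i=\gamma Q_i$. The linearization of \eqref{constraint} now reads $D'v'+3D(v-\gamma)=0$. Since $D''=-3D<0$, this says that $v-\gamma$ is a constant multiple of the strictly decreasing function $D'$. But $v$ vanishes at both ends, so $v=\gamma=0$. This proves the claim.

At the shells we have $y=0$, and $y'=0$ because $h$ vanishes there. Also $W=0$ means that $\Box Y=\beta h=\chi A$ for some $A\in\cN$. Green's formula gives $\int\chi|A|^2=\int\langle Y,\Box A\rangle=0$, so $A=0$ by \eqref{Ninj}. Thus $Y$ solves the ODE with zero Cauchy data, and $Y=0$.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

Fix $k$ so large that Lemma \ref{lem:close} gives $0.9\le V^2\le1.1$. Let $\Xi$ be the compact convex set of parameters $\xi=(s,p,q,\sigma)$ satisfying \eqref{srange} and
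$$|p_j|,|q_j|\le\delta_k,\qquad\frac1{4k}\le\sigma\le\frac1k.$$
From here on, constants $c,C$ may depend on $k$, but not on $\xi\in\Xi$ or on the large integer $m$. The symbol $o(1)$ refers to $m\to\infty$ and is uniform in $\xi$.

\subsection{Inserting the black holes}
We set
$$\eps=\frac1m,\qquad N=km^2,\qquad\kappa=\frac{m^2}{4\pi\sigma},\qquad\mu_j=\frac{V_j}{4\kappa}=\pi\sigma V_j\eps^2.$$
Let $\cA$ be the set of the $N$ points with $r\in\{r_1,\dots,r_k\}$ and $x_1,x_2\in2\pi\eps\mathbb Z$. Near the $j$th shell consider the coframe $(\vartheta^0,\dots,\vartheta^3)=(V_jd\theta,a_jdx_1,b_jdx_2,dr)$ and the flat metric $\mathbf e_j=\sum(\vartheta^i)^2$. About a point of $\cA$ on this shell we use centered coordinates $z\in\R^3$ with $dz_i=\vartheta^i$, and we put
\begin{equation}\label{schw}
\mathbf s_j=\Big(\frac{1-F}{1+F}\Big)^2(\vartheta^0)^2+(1+F)^4|dz|^2,\qquad F=\frac{\mu_j}{2|z|}\le1.
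\end{equation}
This is the Riemannian Schwarzschild metric of mass $\mu_j$. It is smooth at $|z|=\mu_j/2$, because $V_j\theta$ has period $8\pi\mu_j$.

Let $M$ be the complement of the balls $\{|z|<\mu_j/2\}$, and let $X$ be as in Section \ref{sec:reform}. Choose a cutoff $0\le\zeta\le1$ with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$, and a constant $0<c\le\min\{1,a_j,b_j\}$. Our approximate solution is the smooth metric on $X$ given by
\begin{equation}\label{g0}
\G_0=\bar\G+\sum_j\zeta\Big(\frac{|r-r_j|}{4\eps}\Big)(\mathbf e_j-\bar\G)+\sum_{\cA}\zeta\Big(\frac{|z|}{c\eps}\Big)(\mathbf s_j-\mathbf e_j).
\end{equation}
It is invariant under the group $\Gamma$ generated by $O(2)$, the translations of $x_1$ and $x_2$ by $2\pi\eps$, and the two reflections $x_i\mapsto-x_i$. All tensors below are $\Gamma$-invariant.

\subsection{Weighted spaces}
Let $\rho$ be the $\bar g$-distance to $\cA$, so that $C^{-1}\eps^2\le\rho\le C$ on $X$. The metric $\G_0$ is Schwarzschild where $\rho\ll\eps$ and equals $\bar\G$ where $\rho\gg\eps$. In between it is within $\cO(\eps)$ of $\mathbf e_j$, with all derivatives taken at the scale $\eps$. In particular $|\nabla^i\Rm_{\G_0}|\le C_i\rho^{-2-i}$.

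Fix $\alpha\in(0,1)$. For a positive weight $\varpi$ we define, using $\G_0$,
$$\|T\|_{l,\varpi}=\sup_X\varpi^{-1}\Big(\sum_{i\le l}\rho^i|\nabla^iT|+\rho^{l+\alpha}[\nabla^lT]_\alpha\Big).$$
The H\"older quotient is taken by parallel transport along geodesics whose length is at most a small fixed multiple of $\rho$. Pulling back by the exponential map, we see that the interior Schauder estimates hold uniformly in these norms. Our main weight is
$$\omega=\eps^{3/2}\rho^{-1/2}+\eps^{1/2}\rho^{1/2}\le C\eps^{1/2}.$$
The tensor $\Ric_{\G_0}-\G_0$ vanishes where $\rho\gg\eps$, and elsewhere it is $\cO(1/\eps)$. The same holds for its derivatives at the scale $\rho$. Hence
\begin{equation}\label{error}
\|\Ric_{\G_0}-\G_0\|_{0,\omega\rho^{-2}}\le C.
\end{equation}

Consider a sequence with $m\to\infty$ and $\xi$ convergent, choose base points $o\in X$, and dilate lengths by a factor comparable to $1/\rho(o)$. Along a subsequence we obtain one of five limits. In the last four we unwrap the circle, and regard tensors as matrix-valued functions on a three-dimensional space.
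\begin{enumerate}[(I)]
\item If $\rho(o)\sim\eps^2$, the limit is the Schwarzschild manifold.
\item If $\eps^2\ll\rho(o)\ll\eps$, it is $\R^3\setminus\{0\}$.
\item If $\rho(o)\sim\eps$, it is the flat manifold $(\mathbb T^2\times\R)\setminus\{0\}$. In units of $\eps$, the torus has sides $2\pi a_j$ and $2\pi b_j$.
\item If $\eps\ll\rho(o)\ll1$, it is a half-space $\{\pm z_3>0\}$, and limits of invariant tensors depend only on $z_3$.
\item If $\rho(o)\sim1$, it is the complement of the shells with the metric $\bar\G$. Limits of invariant two-tensors are diagonal and depend only on $r$, and limits of invariant one-forms have the form $y(r)dr$.
\end{enumerate}
Tensors which are bounded in $\|\cdot\|_{2,\varpi}$ subconverge in $\mathcal C^2_{\rm loc}$ after division by $\varpi(o)$. The limit is bounded by a multiple of the limit of $\varpi/\varpi(o)$.

\subsection{The modified equation}
With $\beta_0$ the Bianchi operator of $\G_0$, we define
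$$W(h)=(1-\Pi)\beta_0h,\qquad\cF(h)=\Ric_\G-\G+\delta^*_\G W(h),\qquad\G=\G_0+h.$$
We will solve $\cF(h)=0$ modulo $5k$ tensors. Fix $\varphi\in\mathcal C^\infty_c(3,4)$ with $\varphi\ge0$ and $\int\varphi=1$, and set
$$\Psi^i_j=\frac1\eps\,\varphi\Big(\frac{r-r_j}\eps\Big)(\vartheta^i)^2\quad(0\le i\le3),\qquad
\Psi^4_j=\frac{\eps^{1/2}}{\mu_j}\sum\zeta\Big(\frac{|z|}{\mu_j}\Big)\nabla^2u.$$
The sum runs over the holes on the $j$th shell, $u=(1+F^2)z_3$, and the Hessian is that of $\mathbf s_j$. These tensors are bounded in $\|\cdot\|_{0,\omega\rho^{-2}}$. We write $\lambda\cdot\Psi=\sum\lambda^i_j\Psi^i_j$, and $h\perp\Psi$ means that $h$ is $L^2(\G_0)$-orthogonal to every $\Psi^i_j$.

\section{Linear analysis}\label{sec:linear}

\subsection{A single horizon and the operator $\mathbb L$}
Given a function $w$ on $\Ss^2$, let $\phi_w$ be its decaying harmonic extension to $\{|z|\ge1\}$. The operator of \cite{FMR} is
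$$\mathbb Lw=-\partial_{|z|}\phi_w-2w.$$
It multiplies a spherical harmonic of degree $l$ by $l-1$, so its kernel consists of the linear functions.

For $e\in\R^3$, the function $u_e=(1+F^2)\,e\cdot z$ is smooth and harmonic on the Schwarzschild manifold \eqref{schw}. This manifold is Ricci-flat, so $\nabla^*\nabla\,du_e=0$ and $\Delta_L\nabla^2u_e=0$. Moreover $\nabla^2u_e$ is trace-free and $\cO(|z|^{-2})$, and for $e\neq0$ it is nonzero on a dense set.

The next lemma is a linearized form of black hole uniqueness. Statements of this kind go back to the mode analysis of Regge and Wheeler \cite{RW}. We give a direct proof.

\begin{lem}\label{lem:schw}
Let $h$ be a smooth $O(2)$-invariant symmetric two-tensor on the Schwarzschild manifold, with $\Delta_Lh=0$ and $|h|=\cO(|z|^{-1/2})$. Then $h=\nabla^2u_e$ for some $e\in\R^3$.
\end{lem}

\begin{proof}
We scale so that $F=1/|z|$. By elliptic estimates, each derivative of $h$ decays by one further power of $|z|$. By \eqref{bianchi} we have $\nabla^*\nabla\beta h=0$, so $\beta h=0$ by the maximum principle. Hence $\Ric'(h)=0$.

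We use the variables of the appendix: $F=(1-V)/(1+V)$, $\tilde g=(1+F)^{-4}g$ and $B=2F^{-4}|dF|^2_{\tilde g}$. In the background $\tilde g$ is the Euclidean metric on $\{|z|\ge1\}$ and $B=2$. Dots denote the variations induced by $h$. They are smooth up to $|z|=1$. The boundary conditions in \eqref{static} hold for every smooth invariant metric, and here they say that
\begin{equation}\label{capacitor}
F=1,\qquad|dF|_{\tilde g}=1\qquad\text{on }|z|=1.
\end{equation}
In particular $\dot F=\dot B=0$ there. Linearizing $\Delta_{\tilde g}F=0$ gives $\Delta\dot F=\cO(|z|^{-7/2})$. Comparison with multiples of $|z|^{-1}-\frac12|z|^{-3/2}$ shows that $\dot F=\cO(|z|^{-1})$, with the corresponding bounds for derivatives. Thus $\dot B=\cO(1)$ and $d\dot B=\cO(|z|^{-1})$.

Let $S$ be the variation of $\Ric_{\tilde g}$, and let $J=S(z,\cdot)$. Since $\tilde g$ is scalar-flat, $S$ is trace-free and divergence-free, and so $\operatorname{div}J=0$. The linearizations of \eqref{A1} and \eqref{A2} are
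\begin{gather}
d\dot B=2(|z|^2-1)J,\label{lin1}\\
(|z|^2-1)(\partial_iS_{jl}-\partial_jS_{il})+4(z_iS_{jl}-z_jS_{il})+2(J_i\delta_{jl}-J_j\delta_{il})=0.\label{lin2}
\end{gather}
By \eqref{lin1} we have $J=\cO(|z|^{-3})$ and $\operatorname{div}(\dot BJ)=2(|z|^2-1)|J|^2$. Integrating this produces no boundary terms, so $J=0$. Contracting \eqref{lin2} with $z_i$ now gives
$$(|z|^2-1)(z\cdot\partial S+S)+4|z|^2S=0.$$
Therefore $|z|(|z|^2-1)^2S$ is constant along rays. It vanishes at $|z|=1$, so $S=0$.

In dimension three this means that the linearized curvature tensor vanishes. As $\{|z|\ge1\}$ is simply connected, $\dot{\tilde g}=\mathscr L_Y|dz|^2$ for some vector field $Y$. The second derivatives of $Y$ are combinations of first derivatives of $\dot{\tilde g}$. After subtracting a rotation we may therefore assume $\partial^iY=\cO(|z|^{1/2-i})$.

The function $\dot F-Y\cdot\nabla F$ is harmonic and decays. On the unit sphere it equals $w=Y\cdot z$, so it is $\phi_w$. The variation of the second condition in \eqref{capacitor} is
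$$0=Y\cdot\nabla|dF|-\partial_{|z|}\phi_w=\mathbb Lw.$$
Thus $w$ is linear. Subtracting a constant vector from $Y$, we may assume $w=0$. Then $Y$ is tangent to the unit sphere and $\dot F=Y\cdot\nabla F$. So $Y$ lifts to a Lipschitz vector field on the Schwarzschild manifold, and $h$ is the Lie derivative of the metric along $Y$.

Now $\nabla^*\nabla Y=\beta h=0$ weakly, so $Y$ is smooth. Its Cartesian components satisfy $\Delta Y=\cO(|z|^{-5/2})$ and grow sublinearly. Hence $Y$ tends to a constant vector $e/2$ at infinity. The maximum principle gives $Y=\frac12\nabla u_e$, and so $h=\nabla^2u_e$.
\end{proof}

\subsection{Uniform invertibility}
By \eqref{bianchi}, the linearization of $\cF$ at $0$ is
$$\cL h=\Ric'(h)-h+\delta^*W(h)=\tfrac12\Delta_Lh-h-\delta^*\Pi\beta_0h.$$
The last term has finite rank and is supported at a fixed distance from the shells.

\begin{prop}\label{prop:linear}
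For $m$ large and every invariant $E\in\mathcal C^{0,\alpha}$, there is a unique pair $(h,\lambda)$ with $h\in\mathcal C^{2,\alpha}$ invariant, $h\perp\Psi$ and $\cL h=E+\lambda\cdot\Psi$. It satisfies
$$\|h\|_{2,\omega}+|\lambda|\le C\|E\|_{0,\omega\rho^{-2}}.$$
\end{prop}

\begin{proof}
The operator $\cL$ is a compact perturbation of $\frac12\nabla^*\nabla+1$, and we have added $5k$ unknowns and $5k$ conditions. The problem thus has index zero, and it suffices to prove the estimate.

Suppose that it fails. Then there is a sequence with $m\to\infty$, $\|h\|_{2,\omega}+|\lambda|=1$ and $\|E\|_{0,\omega\rho^{-2}}\to0$. We may assume that $\xi$ and $\lambda$ converge. We show that every limit $H$ of $h/\omega(o)$ vanishes, and that $\lambda$ tends to zero.

In case (I) we have $H=\cO(|z|^{-1/2})$, and $\Delta_LH$ is a positive multiple of $\lambda^4_j\zeta\nabla^2u$. Pair this with $\nabla^2u$ and integrate by parts. The boundary terms at radius $R$ are $\cO(R^{-3/2})$, so $\lambda^4_j=0$. By Lemma \ref{lem:schw} and the two reflections, $H$ is a multiple of $\nabla^2u$. It is orthogonal to $\zeta\nabla^2u$, so $H=0$.

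In case (II) the components of $H$ are harmonic on $\R^3\setminus\{0\}$ and bounded by $C|z|^{-1/2}$, so they vanish.

In case (III) we have, up to a positive factor,
$$-\tfrac12\Delta H=\varphi(z_3)\diag(\lambda^0_j,\dots,\lambda^3_j).$$
The singularity at the origin is $\cO(|z|^{-1/2})$, hence removable, and $H=\cO(|z_3|^{1/2})$ at infinity. The average of $H$ over $\mathbb T^2$ is affine near each end, so it is constant there. Integrating the equation gives $\lambda^i_j=0$ for $i\le3$. Then $H$ is harmonic with sublinear growth, so it is constant. The off-diagonal entries vanish by the reflections, and the diagonal entries vanish because $h\perp\Psi$.

In case (IV) the tensor $H$ is affine in $z_3$ and bounded by $C|z_3|^{1/2}$, so it vanishes. In case (V) it tends to zero at the shells, and Lemma \ref{lem:bulk} gives $H=0$.

Using (I) and (III) at each shell we get $\lambda\to0$. Choosing $o$ to maximize $|h|/\omega$ we get $\sup|h|/\omega\to0$. After an integration by parts, the finite rank term is controlled by this supremum. The Schauder estimates now give $\|h\|_{2,\omega}\to0$, a contradiction.
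\end{proof}

\section{Solving the nonlinear problem}\label{sec:nonlinear}

Write $\cF(h)=\cF(0)+\cL h+Q(h)$. Since $\omega\le C\eps^{1/2}$, we have
$$\|Q(h)-Q(h')\|_{0,\omega\rho^{-2}}\le C\eps^{1/2}\big(\|h\|_{2,\omega}+\|h'\|_{2,\omega}\big)\|h-h'\|_{2,\omega}$$
on the ball of radius $\eps^{-1/4}$. By \eqref{error}, Proposition \ref{prop:linear} and the contraction principle, for large $m$ this ball contains exactly one solution of
\begin{equation}\label{projected}
\cF(h)=\lambda\cdot\Psi,\qquad h\perp\Psi,
\end{equation}
and this solution satisfies
\begin{equation}\label{hbound}
\|h\|_{2,\omega}+|\lambda|\le C.
\end{equation}
It is smooth by elliptic regularity.

For fixed $m$, we can identify the manifolds $X$ for nearby $\xi$ equivariantly, in such a way that $\G_0$, $\Pi$ and $\Psi$ depend continuously on $\xi$ in $\mathcal C^\infty$. By \eqref{hbound}, a limit of solutions is a solution in the ball of uniqueness. Hence $\lambda$ is a continuous function of $\xi$.

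It remains to choose $\xi$ so that $\lambda=0$ and $W(h)=0$. We first treat the $3k$ multipliers which are tangent to the shells.

\begin{lem}\label{lem:mult}
Let $\eta=(\eta_0,\dots,\eta_3)=(-1,1,1,1)$. For $i=0,1,2$ and $1\le j\le k$,
$$e^i_j:=D_j\lambda^i_j+[P_i]_j+\eta_i\sigma V_j^2=o(1).$$
\end{lem}

\begin{proof}
It suffices to consider sequences along which $\xi$ and $\lambda$ converge. Pass to the limit (III) at the $j$th shell, and let $H_0$ and $H$ be the limits of $(\G_0-\mathbf e_j)/\eps$ and $h/\eps$. By \eqref{g0},
$$H_0=\frac{2\pi\sigma V_j}{|z|}\diag(\eta)\ \text{ near }0,\qquad(H_0)_{ii}=\frac{2P_i^\pm}{D_j}z_3\ \text{ for }\pm z_3\ge8,\ i\le2,$$
where $P_i^\pm$ are the one-sided values at the shell. In particular $\beta H_0=0$ near the origin. The tensor $H$ is $\cO(|z|^{-1/2})$ at the origin and $\cO(|z_3|^{1/2})$ at infinity. Taking the limit in \eqref{projected}, and adding the contribution of the pole of $H_0$, we find
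$$-\tfrac12\Delta(H_0+H)-\delta^*\beta H_0=\varphi(z_3)\diag(\lambda^0_j,\dots,\lambda^3_j)+4\pi^2\sigma V_j\diag(\eta)\,\delta_0$$
as distributions on $\mathbb T^2\times\R$, where $\delta_0$ is the unit point mass.

We average the $ii$ entry, for $i\le2$, over $\mathbb T^2$, which has area $4\pi^2a_jb_j$. The term $\delta^*\beta H_0$ is a tangential derivative and drops out. The average of $H_{ii}$ is affine and sublinear near each end, so it is constant there. Integrating in $z_3$ gives
$$-\frac{[P_i]_j}{D_j}=\lambda^i_j+\eta_i\frac{\sigma V_j}{a_jb_j}.$$
Multiplying by $D_j=V_ja_jb_j$ shows that $e^i_j$ vanishes in the limit.
\end{proof}

\begin{prop}\label{prop:exist}
For every large $m$ there exists $\xi_m\in\Xi$ for which $\widehat\G=\G_0+h$ satisfies $\Ric_{\widehat\G}=\widehat\G$. Every accumulation point of $\xi_m$ satisfies \eqref{balance}.
\end{prop}

\begin{proof}
Define a continuous map $\xi\mapsto(s',p',q',\sigma')$ by
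$$\sigma'=\frac{\frac12-\sum_je^0_j}{\sum_jV_j^2},\qquad s_j'=\sigma'V_j^2+e^0_j,\qquad p_j'=e^0_j+e^1_j,\qquad q_j'=e^0_j+e^2_j.$$
Then $\sum s_j'=\frac12$. By Lemma \ref{lem:mult} and the bounds $0.9\le V_j^2\le1.1$, this map sends $\Xi$ into itself when $m$ is large. Brouwer's theorem gives a fixed point $\xi_m$. By \eqref{jumps} and the definition of $e^i_j$, at this point $\lambda^i_j=0$ for $i=0,1,2$. The last assertion of the proposition follows from Lemma \ref{lem:mult}.

We now use the Bianchi identity to remove the other multipliers. Let $W=W(h)$. Applying the Bianchi operator of $\widehat\G$ to \eqref{projected} gives
\begin{equation}\label{Weq}
\Box_{\widehat\G}W=2\beta_{\widehat\G}\sum_j\big(\lambda^3_j\Psi^3_j+\lambda^4_j\Psi^4_j\big),\qquad\Pi W=0.
\end{equation}
We regard this as a homogeneous linear system for $(W,\lambda^3,\lambda^4)$, and claim that for large $m$ it has only the trivial invariant solution.

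This time we use the weight $\varpi=(\eps/\rho)^{3/2}$. The one-forms $\beta_{\widehat\G}\Psi^3_j$ and $\beta_{\widehat\G}\Psi^4_j$ are bounded in $\|\cdot\|_{0,\varpi\rho^{-2}}$. If the claim fails, there is a sequence of solutions with $m\to\infty$ and $\|W\|_{2,\varpi}+|\lambda^3|+|\lambda^4|=1$. By \eqref{hbound}, $\widehat\G$ has the same five limits as $\G_0$. Let $A$ be a limit of $W/\varpi(o)$.

In case (I) we have $A=\cO(|z|^{-3/2})$, and $\nabla^*\nabla A$ is a positive multiple of $\lambda^4_j\beta(\zeta\nabla^2u)$. Pair this with $du$. The boundary terms at radius $R$ are $\cO(R^{-1/2})$, and
$$\int\langle\beta(\zeta\nabla^2u),du\rangle=\int\zeta|\nabla^2u|^2>0.$$
Hence $\lambda^4_j=0$, and $A=0$ by the maximum principle.

In case (II) the components of $A$ are harmonic on $\R^3\setminus\{0\}$ and bounded by $C|z|^{-3/2}$, so they vanish.

In case (III) the form $A$ decays at infinity and is $\cO(|z|^{-3/2})$ at the origin, so it has at most a pole of order $|z|^{-1}$ there. Up to a positive factor,
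$$\Delta A=\lambda^3_j\varphi'(z_3)\,dz_3+A_0\,\delta_0$$
for some constant covector $A_0$. Average over $\mathbb T^2$ and use the decay at both ends. One integration gives $A_0=0$, and a second gives $\lambda^3_j=0$. Then $A$ is harmonic and decays, so $A=0$.

In case (IV) the form $A$ is affine and bounded by $C|z_3|^{-3/2}$, so it vanishes. In case (V) we have $A\in\cN$ and $\Pi A=0$, so $A=0$ by \eqref{Ninj}.

As in Proposition \ref{prop:linear}, the Schauder estimates now contradict the normalization. This proves the claim. Thus $W=0$ and $\lambda=0$, and \eqref{projected} says that $\widehat\G$ is Einstein.
\end{proof}

\section{Convergence to the Einstein universe}\label{sec:conv}

Write the metric of Proposition \ref{prop:exist} as $\widehat\G=\widehat V^2d\theta^2+\widehat g$. By Section \ref{sec:reform}, $(M,\widehat g,\widehat V)$ solves \eqref{static}. In this section the constants in $\cO(1/k)$ and $C_1$ are independent of $k$, while $o(1)$ still refers to $m\to\infty$ with $k$ fixed.

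We have $\mu_j\le C_1/N$. By \eqref{g0}, \eqref{hbound} and Lemma \ref{lem:close},
\begin{equation}\label{final}
|\widehat g-g_{\Ss^3}|+|\widehat V^2-1|\le\frac{C_1}k+\frac{C_1}{N\rho}+o(1).
\end{equation}
Since the conformal factor in \eqref{schw} lies in $[1,16]$, we also have, on all of $M$,
\begin{equation}\label{twosided}
\big(1-C_1/k-o(1)\big)g_{\Ss^3}\le\widehat g\le C_1g_{\Ss^3},\qquad\widehat V\le C_1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{prop:exist} and Lemma \ref{lem:close}, both $2k\sigma$ and $2ks_j$ equal $1+\cO(1/k)+o(1)$. Each horizon on the $j$th shell therefore has mass
$$(1+o(1))\mu_j=\big(1+\cO(1/k)+o(1)\big)\frac\pi{2N}.$$
The $j$th shell lies at $\sin^2(\pi r/2L)=j/k+\cO(1/k)+o(1)$. The round measure is uniform in the variables $\sin^2(\pi r/2L)$, $x_1$ and $x_2$, so $\cA$ becomes equidistributed as $k$ and $m$ grow. Now take $k=n$, and take $m=m_n$ so large that all the terms $o(1)$ in this section are at most $1/n$. This gives (i), and (ii) follows from \eqref{final}.
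\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Consider the projection $X\to M\subset\Ss^3$. Its fibers have length $o(1)$ and its image is $o(1)$-dense. By \eqref{twosided} it increases distances by at most $\cO(1/k)+o(1)$.

For the reverse inequality, consider the round balls of radius $\eps^{3/2}$ about the points of $\cA$. Their centers are at least $C^{-1}\eps$ apart, so a minimizing round geodesic meets at most $C/\eps$ of them. Rerouting it along their boundaries adds at most $C\eps^{1/2}$ to its length. Outside these balls $1/(N\rho)=o(1)$, so \eqref{final} applies. Finally, every point of $M$ inside such a ball is within $\widehat g$-distance $o(1)$ of its boundary. Thus the projection distorts distances by $\cO(1/k)+o(1)$.

The normalized volume of $\widehat\G$ projects to a multiple of $\widehat V\,d\Vol_{\widehat g}$. Along the sequence of Theorem \ref{thm1} this converges to the round measure, by \eqref{final} and \eqref{twosided}. This proves the convergence. By \eqref{hbound}, the curvature on each horizon is comparable to $\mu_j^{-2}$, hence to $N^2$, and the horizons become dense.

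Given a lens space $\Ss^3/\mathbb Z_d$, we take every $m_n$ divisible by $d$. Then $\mathbb Z_d$ is a subgroup of $\Gamma$ which acts freely on $\Ss^3$, hence on $X$. The quotients are the required Einstein manifolds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Since $\int_0^LD\,dr=\frac12$, we have
$$\Vol(X,\widehat\G)=(1+o(1))\frac{2\pi}\kappa\,2\pi^2=(1+o(1))\frac{8\pi^4}N\,2k\sigma.$$
Let $\Sigma_k$ be the set of values of $2k\sigma$ at the points of $\Xi$ which satisfy \eqref{balance}. This set is compact, and by Lemma \ref{lem:sigma} it lies in $(1,1+\cO(1/k)]$. We can therefore choose perfect squares $k_1<\dots<k_\ell$ for which the sets $\Sigma_{k_i}$ are pairwise disjoint.

Let $d$ be a large multiple of all the $\sqrt{k_i}$, and apply Proposition \ref{prop:exist} with $k=k_i$ and $m=d/\sqrt{k_i}$. This gives $\ell$ Einstein metrics on the same manifold $\#_{N-1}(\Ss^2\times\Ss^2)$, with $N=d^2$. For the $i$th of them, the distance from $N\Vol/(8\pi^4)$ to $\Sigma_{k_i}$ tends to zero as $d\to\infty$. The volumes are therefore pairwise different when $d$ is large. The scalar curvature of unit volume Einstein metrics is locally constant on the moduli space \cite[Corollary 12.52]{Bes}, so these metrics lie in different components.
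\end{proof}

\appendix
\section{Conformal setting}

Here we derive the identities used in Lemma \ref{lem:schw}. They are a form of the identities behind Robinson's proof of black hole uniqueness \cite{Rob}, written in the conformal metric of \cite{BM}.

Let $V\Ric_g=\nabla^2V$ and $\Delta_gV=0$ on a three-manifold, with $0<V<1$. Set
$$F=\frac{1-V}{1+V},\qquad\tilde g=(1+F)^{-4}g,\qquad\psi=F^{-2},\qquad B=2F^{-4}|dF|^2_{\tilde g}.$$
From now on all operators and curvatures refer to $\tilde g$.

\begin{lem}
The metric $\tilde g$ is scalar-flat, $F$ is harmonic, and
\begin{gather}
dB=(\psi-1)\Ric(\nabla\psi,\cdot),\label{A1}\\
(\psi-1)(\nabla_iR_{jl}-\nabla_jR_{il})+2(\psi_iR_{jl}-\psi_jR_{il})+\psi^n(R_{in}\tilde g_{jl}-R_{jn}\tilde g_{il})=0.\label{A2}
\end{gather}
\end{lem}

\begin{proof}
The metric $g$ is scalar-flat and $\tilde g=((1+V)/2)^4g$, so $\tilde g$ is scalar-flat. Reading the conformal change backwards shows that $1+F$ is harmonic.

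The static equations say that the metric $V^2g=(1-F^2)^2\tilde g$ has Ricci tensor $2\,d\log V\otimes d\log V$, which equals $8(1-F^2)^{-2}dF\otimes dF$. The conformal transformation law for the Ricci tensor gives
$$(1-F^2)\Ric=-2F\nabla^2F+6\,dF\otimes dF-2|dF|^2\tilde g.$$
Equivalently, $\nabla^2\psi=\psi(\psi-1)\Ric+B\tilde g$. On a scalar-flat three-manifold the Ricci identity reads
$$\nabla_i\nabla_j\psi_l-\nabla_j\nabla_i\psi_l=-(\psi_iR_{jl}-\psi_jR_{il})-\psi^n(R_{in}\tilde g_{jl}-R_{jn}\tilde g_{il}).$$
Combining the last two formulas,
\begin{multline*}
\psi(\psi-1)(\nabla_iR_{jl}-\nabla_jR_{il})+2\psi(\psi_iR_{jl}-\psi_jR_{il})\\
+(B_i+\psi^nR_{in})\tilde g_{jl}-(B_j+\psi^nR_{jn})\tilde g_{il}=0.
\end{multline*}
The trace over $j$ and $l$ is \eqref{A1}. Substituting it back and dividing by $\psi$ gives \eqref{A2}.
\end{proof}

The proof only differentiates and combines the static equations. The linearizations of these identities therefore hold for every solution of the linearized equations.

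\end{document}
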